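# The Witt ring determines a function field over a number field

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be a finitely generated field of characteristic zero that is not a number field. We prove that every Witt equivalence between $K$ and another finitely generated field is induced by a unique field isomorphism. Thus $K$ is determined by its Witt ring, by its Milnor $K$-ring modulo 2, and by a canonical quotient of its absolute Galois group of exponent 4. This completes the classification of finitely generated fields of characteristic zero up to Witt equivalence and answers the questions of Gładki and Marshall.

## 1. Introduction

Write $\operatorname{Sq}K=K^\times/K^{\times2}$. A *Witt equivalence* from $K$ to $L$ is a group isomorphism $\alpha:\operatorname{Sq}K\to\operatorname{Sq}L$ such that $\alpha(-1)=-1$, and $\langle a,b\rangle$ represents $c$ if and only if $\langle\alpha a,\alpha b\rangle$ represents $\alpha c$. By Harrison's criterion, one exists exactly when the Witt rings $W(K)$ and $W(L)$ are isomorphic [GM1, Proposition 3.2]. We then write $K\sim L$.

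### Previous results

Witt equivalence of global fields was classified by Perlis, Szymiczek, Conner and Litherland [PSCL] and Carpenter [Ca]. It is very coarse: the number fields of a given degree form finitely many classes. In characteristic 2, work of Baeza and Moresi [BM] shows that Witt equivalent finitely generated fields of transcendence degree at least two are isomorphic.

For function fields over number fields, the strongest results I know are those of Gładki and Marshall [GM1]. Using [AEJ], they showed that a Witt equivalence matches Abhyankar valuations. For number fields $k,l$ and $n\ge1$, they deduced that $k(x_1,\dots,x_n)\sim l(x_1,\dots,x_n)$ forces $k\sim l$ and equality of the 2-ranks of the class groups. They left open even whether the function fields of conics over $\mathbb Q$ form infinitely many classes [GM2].

The related reconstruction theorems use richer invariants or other constant fields.

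- Pop [Po1] proved that the full absolute Galois group determines an infinite finitely generated field, up to inseparability. Mochizuki's pro-$p$ theorem [Mo] retains the full Galois group of the base field.
- Integral Milnor $K$-theory suffices in dimension at least two over finite or algebraically closed constants [CP]. Rational Milnor $K$-theory suffices in transcendence degree at least five [To].
- A recent preprint of OpenAI [OA] reconstructs function fields from mod-$\ell$ Milnor $K$-theory. It requires algebraically closed constants and dimension at least two.

### New results

**Theorem A.** *Let $K$ be a finitely generated field of characteristic zero that is not a number field, and let $L$ be any finitely generated field. Every Witt equivalence from $K$ to $L$ is induced by a unique field isomorphism $K\to L$.*

The theorem includes function fields of curves. Number fields must be excluded, by the results above. Fields $K$ of odd characteristic are not treated here.

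Let $\mathcal G_K$ be the Galois group over $K$ of the compositum of all Galois extensions whose group embeds in the dihedral group of order 8. This is the $W$-group of Mináč and Spira [MS]. It has exponent dividing 4 and nilpotency class at most 2.

**Corollary B.** *Let $K,L$ be finitely generated of characteristic zero, with $K$ not a number field. The following are equivalent:*

1. *$K\cong L$;*
2. *$W(K)\cong W(L)$ as rings;*
3. *$K^M_*(K)/2\cong K^M_*(L)/2$ as graded rings;*
4. *$\mathcal G_K\cong\mathcal G_L$ as profinite groups.*

**Corollary C.** *For such $K,L$, let $\Omega/K$ and $\Omega'/L$ be Galois extensions with $\Omega,\Omega'$ quadratically closed. Every isomorphism of profinite groups $\operatorname{Gal}(\Omega/K)\to\operatorname{Gal}(\Omega'/L)$ is induced by a unique field isomorphism $\Omega\to\Omega'$ carrying $K$ onto $L$.*

For algebraic closures, Corollary C recovers Pop's theorem for these fields. For maximal 2-extensions, it is an absolute pro-2 form of Grothendieck's birational anabelian conjecture. The questions of [GM1] and [GM2] are answered in §6.

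### Outline

For curves, [GM1] gives a bijection of closed points. In §3 we show that, at almost all primes, it preserves residue characteristics, congruences between points, and distances between unramified points. In §4 we transport the fibres $t=n$ of a rational function through this bijection. Their Chow forms have polynomially bounded height and are periodic modulo almost every prime. This forces them to depend algebraically on $n$, which produces the image of $t$. Section 5 reduces higher dimensions to curves.

## 2. Preliminaries

We often identify a nonzero element with its square class. For a valuation $v$ of $K$, let $Kv$ be its residue field. Let $T_v\subseteq U_v\subseteq\operatorname{Sq}K$ be the images of the principal units and the units, so that $U_v/T_v=\operatorname{Sq}(Kv)$.

Let $\dim K$ be the transcendence degree over the prime field, plus one in characteristic zero. A valuation $v$ of a finitely generated field $K$ is *Abhyankar* if its rational rank is $\dim K-\dim Kv$. Its value group and residue field are then finitely generated.

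**Theorem 2.1** ([GM1, Theorem 7.5 and Corollary 7.8]). *Let $\alpha$ be a Witt equivalence between infinite finitely generated fields $K,L$. Then $\dim K=\dim L$, and $\operatorname{char}K=0$ if and only if $\operatorname{char}L=0$.*

*There is a unique bijection $v\mapsto v'$, between the Abhyankar valuations whose residue fields are not finite of characteristic 2, such that $\alpha(T_v)=T_{v'}$. It preserves rational rank and coarsening. If $Kv$ is infinite, then $\alpha(U_v)=U_{v'}$, and the induced map $\operatorname{Sq}(Kv)\to\operatorname{Sq}(Lv')$ is a Witt equivalence.*

In particular, residue characteristic zero is preserved. In Theorem A the group $\operatorname{Sq}K$ is infinite, so $L$ is infinite. Hence $L$ has characteristic zero and the same transcendence degree as $K$.

**Lemma 2.2.** *Let $M$ be finitely generated over a field $k$ of characteristic zero. Let $x,y\in M$, with $x$ transcendental over $k$. If $(y-c)/(x-c)\in M^{\times2}$ for all $c\in\mathbb Q$, then $x=y$.*

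*Proof.* Enlarge $k$ so that $M/k(x)$ is finite. For all but finitely many $c$, the function $x-c$ has a simple zero that is not a pole of $y$. There $y-c$ has odd order, so it vanishes. Thus $x-y$ has infinitely many zeros. ∎

It follows that two embeddings of $K$ into a finitely generated field are equal if they induce the same map on square classes. Indeed, they agree on the transcendental elements, which generate $K$. This proves uniqueness in Theorem A.

It also shows that **it suffices to construct an embedding $\sigma:K\to L$ inducing $\alpha$**. The same construction for $\alpha^{-1}$ then gives an inverse to $\sigma$.

## 3. Curves: recovering the arithmetic surface

In §§3–4, let $K=k(C)$ and $L=l(C')$, where $C,C'$ are smooth projective geometrically connected curves over number fields $k,l$. Fix a Witt equivalence $\alpha$. Everything we prove for $\alpha$ also applies to $\alpha^{-1}$.

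### 3.1. Points and branches

Theorem 2.1 gives a bijection $P\mapsto P'$ between closed points. Extend it additively to divisors. Then
$$\operatorname{div}(\alpha f)\equiv(\operatorname{div}f)'\pmod 2.$$

A *branch* of $P$ is a pair $b=(P,\mathfrak P)$, where $\mathfrak P$ is a finite prime of $k(P)$ of odd residue characteristic. Let $v_b$ be the composite of $\operatorname{ord}_P$ and $\operatorname{ord}_{\mathfrak P}$. Theorem 2.1 gives a bijection $b\mapsto b'$ from the branches of $P$ to those of $P'$. Say that $f$ is a *square at $b$* if $f\in T_{v_b}$. Thus
$$f\text{ is a square at }b\iff\alpha f\text{ is a square at }b'.\tag{1}$$

If $f$ is a unit at $P$, it is a square at $b$ exactly when $f(P)$ is a $\mathfrak P$-adic square. For such $f$, put $\nu_b(f)=\operatorname{ord}_{\mathfrak P}f(P)$. Modulo 2, this is defined on all square classes of even order at $P$.

**Lemma 3.1.** *For these classes, $\nu_b(f)\equiv\nu_{b'}(\alpha f)\pmod2$.*

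*Proof.* We approximate by divisorial valuations, in the spirit of [Po2]. Embedded resolution on arithmetic surfaces gives a regular local ring $R$ with fraction field $K$ and parameters $z,\pi$, such that $R_{(z)}=\mathcal O_{C,P}$ and $R/(z)$ is the valuation ring of $\mathfrak P$. Let $v_m$ be the monomial valuation with $v_m(z)=m$ and $v_m(\pi)=1$. It is Abhyankar with infinite residue field. For each unit $f$ at $P$, we have $v_m(f)=\nu_b(f)$ for large $m$.

Suppose $\nu_{b'}(\alpha f)$ is even. Represent $\alpha f$ by a $v_{b'}$-unit $g$, whose residue has order $N$, say. The elements
$$g_1=g,\qquad g_2=1+g-g^N,\qquad g_3=1+g^{-1}-g^{-N}$$
have the same class modulo $T_{v_{b'}}$. Hence $v_m(\alpha^{-1}g_i)\equiv\nu_b(f)\pmod 2$ for all $i$ and large $m$.

For any valuation of $L$, at least one $g_i$ is a unit. Applying this to $v_m'$ and using $\alpha(U_{v_m})=U_{v_m'}$ shows that $\nu_b(f)$ is even. The converse follows by symmetry. ∎

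### 3.2. Matching the primes

Choose $f_1,f_2,f_3\in K^\times$ whose divisors are linearly independent modulo 2. Let $A\subset\operatorname{Sq}K$ be the group they generate, and choose representatives $g_i$ of $\alpha f_i$. Take a finite set $S\ni2$ of rational primes such that:

- $C,C'$ have smooth projective models $\mathcal C,\mathcal C'$ over $\mathcal O_k[1/S]$ and $\mathcal O_l[1/S]$;
- the divisors of the $f_i$ on $\mathcal C$ are horizontal, and the union of their supports is étale over the base;
- the same holds for the $g_i$ on $\mathcal C'$.

For a prime $\mathfrak p$ of $k$ outside $S$, let $v_{\mathfrak p}$ be the valuation of $K$ defined by the fibre $\mathcal C_{\mathfrak p}$. The following hold for $A$, and likewise for $\alpha A$.

**(A1)** The reduction of each nontrivial element of $A$ has odd order at some point of $\mathcal C_{\mathfrak p}$. In particular $A\cap T_{v_{\mathfrak p}}=1$.

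**(A2)** At each closed point $x\in\mathcal C$, some nontrivial element of $A$ is represented by a unit with square residue.

For (A2), at most one component of the supports passes through $x$. So a subgroup of $A$ of order at least 4 is represented by units at $x$, while $\operatorname{Sq}\kappa(x)$ has order 2.

**Lemma 3.2.** *There is a bijection $\mathfrak p\mapsto\mathfrak p'$ between cofinite sets of primes of $k$ and $l$ such that $(v_{\mathfrak p})'=v_{\mathfrak p'}$.*

*Proof.* Let $H\subset\operatorname{Sq}K$ and $H'\subset\operatorname{Sq}L$ be the groups of classes with even divisor. Then $\alpha H=H'$. The image of $l^\times$ has finite index in $H'$, since the quotient embeds in $\operatorname{Pic}(C')[2]$.

The valuation $w=(v_{\mathfrak p})'$ is discrete and lies over a prime $\mathfrak q$ of $l$. The character $w\bmod2$ restricts on $l^\times$ to $0$ or $\operatorname{ord}_{\mathfrak q}\bmod 2$. For fixed $\mathfrak q$, it therefore has only finitely many possible restrictions to $H'$. The characters $v_{\mathfrak p}\bmod2$ are pairwise distinct on $H$. Hence $\mathfrak q$ lies outside $S$ for almost all $\mathfrak p$.

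In that case $w$ has a centre on $\mathcal C'_{\mathfrak q}$. By (A1), $\alpha A\cap T_w=1$. By (A2), the centre is not a closed point. So $w=v_{\mathfrak q}$. Symmetry finishes the proof. ∎

By the Weil bound we may discard finitely many more pairs and assume that $\mathcal C_{\mathfrak p}$ and $\mathcal C'_{\mathfrak p'}$ have rational points. Call the remaining primes *good*.

Fix a good prime $\mathfrak p$, and let $F$ be the henselization of $k$ at $\mathfrak p$. The branches over $\mathfrak p$ are the closed points of $C_F$. Write $\deg b=[F(b):F]$. Let $e(b)$ be the ramification index of $F(b)/F$, and let $\operatorname{red}b\in\mathcal C_{\mathfrak p}$ be the reduction of $b$.

For distinct branches $b,c$ over $\mathfrak p$, take a local equation at $\operatorname{red}b$ for the closure of $c$ in $\mathcal C_{\mathcal O_F}$. Let $i(b,c)$ be the normalized valuation of its value in $F(b)$. This is positive exactly when $\operatorname{red}b=\operatorname{red}c$. Extend $i(b,\cdot)$ additively, viewing divisors on $C$ as divisors on $C_F$. If $f$ is a unit at the point underlying $b$, then
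$$\nu_b(f)=e(b)v_{\mathfrak p}(f)+i(b,\operatorname{div}f).\tag{2}$$

**Lemma 3.3.** *If $b$ lies over a good prime $\mathfrak p$ and $e(b)$ is odd, then $b'$ lies over $\mathfrak p'$. Moreover, $[k(P):k]=[l(P'):l]$ for every $P$.*

*Proof.* Suppose $b'$ lies over $\mathfrak q\ne\mathfrak p'$. Choose $\pi\in l^\times$ of order 1 at $\mathfrak p'$ and order 0 at $\mathfrak q$. The class $\alpha^{-1}\pi$ has even divisor and odd $v_{\mathfrak p}$-value. By (2), $\nu_b(\alpha^{-1}\pi)$ is odd. This contradicts Lemma 3.1.

Given $P$, choose a good prime $\mathfrak p$ that splits completely in $k(P)$. The $[k(P):k]$ branches of $P$ over $\mathfrak p$ give distinct branches of $P'$ over $\mathfrak p'$. Hence $[l(P'):l]\ge[k(P):k]$, and symmetry gives equality. ∎

In particular, if a good prime $\mathfrak p$ splits completely in $k(P)$, then $\mathfrak p'$ splits completely in $l(P')$, and the branches over these primes correspond.

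### 3.3. Continuity and local degrees

A branch $b$ over $\mathfrak p$ defines a point of $C(F(b))$. The points of $C(F(b))$ sufficiently close to it generate $F(b)$ and are pairwise nonconjugate over $F$. We regard these small neighbourhoods as sets of branches. This defines a topology on the branches over $\mathfrak p$. The degree is locally constant, and $i(b,\cdot)$ is locally constant away from $b$.

If $Z$ is a reduced effective divisor on $C_F$, every sufficiently close member of $|Z|$ consists of one branch near each branch of $Z$. This follows from the implicit function theorem.

**Lemma 3.4.** *Let $b_n\to b$ over a good prime $\mathfrak p$. Suppose that $b'$ and all $b_n'$ lie over $\mathfrak p'$, and that $\deg b_n'\le\deg b'$. Then $b_n'\to b'$. In particular $\deg b_n'=\deg b'$ for large $n$.*

*Proof.* The completion $l_{\mathfrak p'}$ has finitely many extensions of bounded degree. We can therefore choose points $\gamma_n\in C'(E)$ over $b_n'$, for a single finite Galois extension $E/l_{\mathfrak p'}$. Let $\gamma$ be a limit point in the compact space $C'(E)$.

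Evaluation at $\gamma$, followed by the valuation of $E$, defines a valuation $w$ of $L$ with finite residue field. Suppose $\gamma$ does not lie over $b'$. Then $w\ne v_{b'}$. These valuations are incomparable, since finite fields have no nontrivial valuations. By weak approximation [EP, Theorem 3.2.7], some $g\in L$ has residue 1 at $w$ and nonsquare residue at $v_{b'}$.

Then $g$ is a square at infinitely many $b_n'$, but not at $b'$. By (1), $\alpha^{-1}g$ is a square at infinitely many $b_n$, but not at $b$. This is impossible, because $\alpha^{-1}g$ is represented by a unit at the point underlying $b$, and $b_n\to b$.

Thus every limit point lies over $b'$. After conjugating the $\gamma_n$, we have $\gamma_n\to\gamma$. For large $n$, the stabilizer of $\gamma_n$ in $\operatorname{Gal}(E/l_{\mathfrak p'})$ is contained in that of $\gamma$. The degree hypothesis forces equality, so $b_n'\to b'$. ∎

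The next lemma is an approximation statement of the Rumely–Moret-Bailly type [MB].

**Lemma 3.5.** *Let $U$ be a neighbourhood of a branch $b$ over $\mathfrak p$. There are reduced effective divisors on $C$, of arbitrarily large degree, all of whose branches over $\mathfrak p$ lie in $U$.*

*Proof.* Let $E$ be the completion of $F(b)$. Replace $U$ by a small open subset of $C(E)$ whose algebraic points lie in $U$. Let $J$ be the Jacobian of $C$. Choose an integer $r\ge\max(1,\dim J)$ for which $C$ has a divisor $D_0$ of degree $r\deg b$. Define
$$\theta:U^r\to J(k_{\mathfrak p}),\qquad(u_i)\mapsto\Big[\sum_i\operatorname{Tr}_{E/k_{\mathfrak p}}(u_i)-D_0\Big].$$
The Abel–Jacobi map on $C^r$ is generically smooth, and the trace $J(E)\to J(k_{\mathfrak p})$ is a submersion. Hence $\theta$ is an open map on some nonempty open set $V$ of tuples with distinct entries.

The image $\theta(V)$ contains a coset $\omega+J_0$ of an open subgroup of the compact group $J(k_{\mathfrak p})$. Let $N\ge3$ be any multiple of the index of $J_0$. Since $-(N-1)\omega\in\omega+J_0$, the set
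$$X=\Big\{(u^{(j)})\in V^N:\sum_j\theta(u^{(j)})=0\Big\}$$
is nonempty. Its projection to any two factors is open, because a third factor can absorb small changes. So the locus where two entries coincide is nowhere dense in $X$.

We obtain a reduced member of $|ND_0|(k_{\mathfrak p})$ composed of points of $U$ and their conjugates. Approximate it by a member of $|ND_0|(k)$. ∎

**Lemma 3.6.** *For good $\mathfrak p$, the map $b\mapsto b'$ is a degree-preserving homeomorphism from the branches over $\mathfrak p$ to those over $\mathfrak p'$.*

*Proof.* Suppose that $b'$ lies over $\mathfrak p'$, but that $b$, a branch of $P$, lies over $\mathfrak q\ne\mathfrak p$. Apply Lemma 3.5 near a branch of degree one over $\mathfrak p$. We obtain a reduced effective divisor $D$, completely split at $\mathfrak p$ and not containing $P$. We take its degree so large that $H^0(C,D)\to k(P)$ is onto.

By weak approximation there are $f_n\in H^0(C,D)$ with $\nu_b(f_n)=1$ and $f_n\to1$ $\mathfrak p$-adically. Write $\operatorname{div}f_n=D_n-D$. For large $n$, we have $v_{\mathfrak p}(f_n)=0$, and $D_n$ is completely split at $\mathfrak p$. Its branches over $\mathfrak p$ converge to those of $D$.

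By Lemmas 3.3 and 3.4, the branches of $D_n'$ over $\mathfrak p'$ converge to those of $D'$. So $i(b',D_n')=i(b',D')$ for large $n$. By (2), $\nu_{b'}(\alpha f_n)$ is even, contradicting Lemma 3.1. Together with symmetry, this shows that the branches over $\mathfrak p$ and $\mathfrak p'$ correspond.

Now suppose $\deg b'>\deg b$ for some $b$ over $\mathfrak p$. By Lemma 3.4, $\deg c'>\deg c$ for all $c$ in a neighbourhood of $b$. Lemma 3.5 then gives a divisor $D$ on $C$ with $\deg D'>\deg D$, contradicting Lemma 3.3. By symmetry, degrees are preserved. Lemma 3.4 now gives continuity in both directions. ∎

### 3.4. Intersection numbers

**Lemma 3.7.** *For distinct branches $b,c$ over a good prime, $i(b,c)\equiv i(b',c')\pmod2$.*

*Proof.* Fix $b$ and put $\delta(c)=i(b,c)-i(b',c')\bmod2$. By Lemma 3.6, $\delta$ is locally constant away from $b$. Extend it additively to divisors on $C_F$ that avoid $b$.

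Let $Z_1,Z_2$ be linearly equivalent reduced effective divisors avoiding $b$. Choose a divisor $D$ on $C$ of large degree, and a reduced $W\in|D-Z_1|(F)$ avoiding $b$, $Z_1$ and $Z_2$. Approximate $Z_j+W$ by $D_j\in|D|(k)$, so that $D_j$ avoids $b$ and $\delta(D_j)=\delta(Z_j+W)$.

Write $D_1-D_2=\operatorname{div}f$, scaling $f\in K^\times$ so that $v_{\mathfrak p}(f)=0$. Formula (2) on both curves and Lemma 3.1 give $\delta(D_1-D_2)=0$. Hence $\delta(Z_1)=\delta(Z_2)$.

Every divisor class of large degree has reduced effective representatives avoiding any given finite set. So $\delta$ defines an additive function on these classes. It extends to a homomorphism $\lambda:\operatorname{Pic}(C_F)\to\mathbb Z/2$ with $\lambda([c])=\delta(c)$ for all $c\ne b$.

The specialization map $\operatorname{Pic}(C_F)\to\operatorname{Pic}(\mathcal C_{\mathfrak p})$ is onto. Its kernel is 2-divisible by Hensel's lemma, since multiplication by 2 is étale on the relative Jacobian. Thus $\lambda$ is a character of $\operatorname{Pic}(\mathcal C_{\mathfrak p})$.

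Suppose $\lambda\ne0$. By class field theory, it defines an unramified quadratic extension of the function field of $\mathcal C_{\mathfrak p}$. By (A2), choose $1\ne f\in A$ such that $\alpha f$ is a square at every branch with reduction $\operatorname{red}b'$. By (A1), the reduction of $f$ defines a ramified quadratic extension.

Chebotarev's theorem gives a closed point $x\ne\operatorname{red}b$, at which $f$ is a unit, that is inert in both extensions. Lift $x$ to a branch $c$ of the same degree. Then $f$ is not a square at $c$, so $\operatorname{red}c'\ne\operatorname{red}b'$ by (1). Hence $i(b,c)=i(b',c')=0$. This contradicts $\delta(c)=\lambda(x)=1$. ∎

For a closed point $x\in\mathcal C_{\mathfrak p}$, let $F_x/F$ be the unramified extension with residue field $\kappa(x)$. The *disc* of $x$ is the set of branches reducing to $x$. Each of them satisfies $F(b)\supseteq F_x$. Call $b$ *minimal* if $F(b)=F_x$.

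By Hensel's lemma, an étale coordinate centred at $x$ over $\mathcal O_{F_x}$ identifies the disc with the set of monic irreducible polynomials $m_b\in F_x[T]$ whose roots have positive valuation. If $\beta$ is a root of $m_b$, then
$$F(b)=F_x(\beta),\qquad i(b,c)=\operatorname{ord}_{F(b)}m_c(\beta).$$
The minimal branches correspond to the elements of the maximal ideal $\mathfrak m$ of $\mathcal O_{F_x}$.

**Lemma 3.8.** *Over a good prime, $b\mapsto b'$ carries the disc of each point $x$ onto the disc of a point $x'$, and $\#\kappa(x)=\#\kappa(x')$. It preserves minimal branches and the numbers $i(b,c)$ between them.*

*Proof.* Join two branches if $i(b,c)$ or $i(c,b)$ is odd. Edges lie within discs. We claim that each disc is connected.

Let $\pi$ be a uniformizer of $F$, and let $c_N$ be the branch given by $T^N-\pi$. For large $N$ we have $i(b,c_N)=e(b)$. So all branches of the disc with odd $e(b)$ lie in one component.

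If $e(b)$ is even, write a uniformizer of $F(b)$ as $h(\beta)$, with $h\in F_x[T]$ and $\deg h<\deg m_b$. Factor $h$. Constants have even order in $F(b)$. So does $m(\beta)$ for each monic irreducible $m$ whose roots have valuation at most zero, because $|m(\beta)|=|m(0)|$. Therefore some factor $m_c$ has $i(b,c)$ odd, and $\deg c<\deg b$. Induction on the degree proves the claim.

By Lemma 3.7, discs therefore correspond. The minimal branches are those of least degree in their disc, so they correspond by Lemma 3.6. We obtain a bijection $\psi:\mathfrak m\to\mathfrak m'$ preserving the parity of $\operatorname{ord}(\beta-\gamma)$.

Within a coset of $\mathfrak m^n$, join distinct $\beta,\gamma$ when $\operatorname{ord}(\beta-\gamma)\equiv n+1\pmod2$. The components of this graph are exactly the cosets of $\mathfrak m^{n+1}$. Indeed, points in different cosets are not joined, while two points in one coset are joined or have a common neighbour.

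By induction, $\psi$ carries cosets of $\mathfrak m^n$ onto cosets of $\mathfrak m'^n$ for every $n$. Thus it preserves $\operatorname{ord}(\beta-\gamma)$. Counting cosets of $\mathfrak m^2$ gives $\#\kappa(x)=\#\kappa(x')$. ∎

In particular, $\mathfrak p$ and $\mathfrak p'$ lie over the same rational prime. Enlarge $S$ so that all primes of $k$ and $l$ outside $S$ are good.

**Proposition 3.9.** *The map $x\mapsto x'$ is a bijection between the closed points of $\mathcal C$ and $\mathcal C'$, with the following properties.*

1. *$\#\kappa(x)=\#\kappa(x')$.*
2. *For every divisor $D$ on $C$ and every $p\notin S$, it carries the reduction of $D$ modulo $p$, as a cycle, to that of $D'$.*
3. *It is a homeomorphism for the Zariski topologies.*
4. *Suppose $f$ is a unit at $x$ and $\alpha f$ is represented by a unit $g$ at $x'$. Then $f(x)$ is a square if and only if $g(x')$ is.*

Here reduction modulo $p$ means the collection of reductions at the primes above $p$.

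*Proof.* Part 1 is Lemma 3.8. A branch $b$ in the disc of $x$ reduces to the cycle $(\deg b/\deg x)\,x$, and both degrees are preserved. This proves part 2. Part 3 follows because fibres and horizontal curves correspond. For part 4, apply (1) to a minimal branch. ∎

## 4. Curves: constructing the isomorphism

From now on, regard $C,C'$ as $\mathbb Q$-schemes. Fix a closed embedding $\mathcal C'\subset\mathbb P^N_{\mathbb Z[1/S]}$. Let $h$ denote the logarithmic Weil height.

Let $t\in K$ be nonconstant. For $a\in\mathbb Z$, let $D_a$ be the divisor of zeros of $t-a$. By Lemma 3.3, the degree $d$ of $D_a'$ over $\mathbb Q$ is independent of $a$. Consider the Chow form
$$\Psi(a)=\prod_{y\in D_a'(\overline{\mathbb Q})}(y_0X_0+\dots+y_NX_N),$$
where points are counted with multiplicity. It is a rational point of the projective space of forms of degree $d$.

**Lemma 4.1.** *There are integers $a_0$ and $M\ge1$ such that $h(\Psi(a))=O(\log(|a|+2))$ for $a\equiv a_0\pmod M$.*

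*Proof.* We have no control at the places in $S\cup\{\infty\}$, so we measure the height against several divisors. Put $r=d(|S|+1)+1$. Choose distinct closed points $Q_1,\dots,Q_r$ of $C$ at which $t$ is regular and unramified. Choose a finite set $S_1\supseteq S$ such that, over $\mathbb Z[1/S_1]$:

- $t$ is a finite morphism $\mathcal C\to\mathbb P^1$;
- the closure of each $Q_j$ is étale over the base and avoids the poles of $t$;
- $t$ is étale along these closures.

Let $\lambda_{j,v}$ be local heights for $Q_j'$, where $v$ runs over the places of $\mathbb Q$. Outside $S$, take those given by intersection multiplicities on $\mathcal C'$. We ignore the finitely many $a$ for which $D_a$ contains some $Q_j$. All bounds below are independent of $a$.

*Places in $S_1\setminus S$.* Choose $a_0$ such that $D_{a_0}$ is reduced and avoids all $Q_j$. As $a\to a_0$ $p$-adically, Lemma 3.6 shows that the branches of $D_a'$ over $p$ converge to those of $D_{a_0}'$. So, for suitable $M$ and $a\equiv a_0\pmod M$, all $\lambda_{j,p}$ at these places are bounded on $D_a'$.

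*Places in $S\cup\{\infty\}$.* The $Q_j'$ are disjoint. Hence there is a constant $B$ with $\min(\lambda_{i,v},\lambda_{j,v})\le B$ for $i\ne j$ at these places. There are at most $d(|S|+1)<r$ pairs $(v,y)$ with $y\in D_a'(\overline{\mathbb Q}_v)$. So some $j=j(a)$ satisfies $\lambda_{j,v}(y)\le B$ for all of them.

*The remaining places.* Suppose the closures of $D_a$ and $Q_j$ meet at a point $x$ outside $S_1$. Both are étale over the base at $x$. Each therefore has a single branch through $x$, which is minimal and has multiplicity one. By Lemma 3.8, the local intersection numbers satisfy $(D_a'\cdot Q_j')_{x'}=(D_a\cdot Q_j)_x$. If the closures do not meet at $x$, both numbers are zero.

Adding the local contributions gives
$$\sum_{y\in D_a'(\overline{\mathbb Q})}h_{Q_j'}(y)\le\sum_{x\text{ outside }S_1}(D_a\cdot Q_j)_x\log\#\kappa(x)+O(1).$$
The sum on the right is the logarithm of the prime-to-$S_1$ part of $|N_{k(Q_j)/\mathbb Q}(t(Q_j)-a)|$. It is $O(\log(|a|+2))$.

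Each $Q_j'$ is ample, so $h\le c\,h_{Q_j'}+O(1)$ for some $c>0$. Finally, $h(\Psi(a))\le\sum_yh(y)+O(1)$. ∎

The next lemma is a projective variant of the Hall–Ruzsa theorem on congruence-preserving sequences [Ha, Ru]. Siegel's lemma is used in a similar way in [PZ, Wa].

**Lemma 4.2.** *Let $\Phi:\mathbb Z_{>0}\to\mathbb P^m(\mathbb Q)$ satisfy $h(\Phi(n))=O(\log(n+1))$. Suppose that, for all but finitely many primes $p$, the reduction of $\Phi(n)$ modulo $p$ depends only on $n\bmod p$. Then $\Phi$ is the restriction of a morphism $\mathbb P^1_{\mathbb Q}\to\mathbb P^m_{\mathbb Q}$.*

*Proof.* Write $\Phi(n)=(x_0(n):\dots:x_m(n))$ with coprime integer coordinates. We may assume that $x_0(n)\ne0$ on a set of positive upper density. Fix $j\ge1$ and a large integer $r$.

Consider polynomials $R(T;X,Y)$ of degree less than $2r$ in $T$ and homogeneous of degree $r$ in $X,Y$. Impose the conditions
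$$R(n;x_0(n),x_j(n))=0\qquad(1\le n\le r^2).$$
These are $r^2$ linear equations in more than $2r^2$ unknowns, with integer coefficients of size $\exp O(r\log r)$. Siegel's lemma gives a nonzero integral solution $R$ with coefficients of size $\exp O(r\log r)$. The implied constants do not depend on $r$.

Suppose $n>r^2$ is the least integer for which $z=R(n;x_0(n),x_j(n))\ne0$. Then $\log|z|=O(r\log n)=O(\sqrt n\log n)$. For every nonexceptional prime $p<n$, the coordinate vectors at $n$ and $n-p$ are proportional modulo $p$, so $p\mid z$. Chebyshev's estimate gives $\log|z|\gg n$. For large $r$ this is a contradiction. Hence the relation holds for all $n$.

Thus $x_j(n)/x_0(n)$, when defined, is a rational root of $R(n;1,Y)$. By Hilbert's irreducibility theorem, outside a set of density zero it is the value at $n$ of one of the finitely many roots of $R(T;1,Y)$ in $\mathbb Q(T)$. Doing this for each $j$, we find a morphism $\rho:\mathbb P^1\to\mathbb P^m$ that agrees with $\Phi$ on a set $\Lambda$ of positive upper density.

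Fix $n_0\ge 1$. Since $\Lambda$ has positive upper density, infinitely many primes $p$ divide some $n-n_0$ with $n\in\Lambda$. For all but finitely many of them,
$$\Phi(n_0)\equiv\Phi(n)=\rho(n)\equiv\rho(n_0)\pmod p.$$
Hence $\Phi(n_0)=\rho(n_0)$. ∎

Call a closed point *prime* if its residue field is a prime field. By Proposition 3.9, prime points correspond, and $\kappa(x)=\mathbb F_p=\kappa(x')$ canonically. We use two standard facts about a dense open subset $V\subset\mathcal C'$.

**(C1)** Every finite étale cover of $V$ splits completely over some prime point. In particular, prime points are dense.

**(C2)** A nonsquare of $L$ has a nonsquare value at some prime point of $V$.

Both follow from Chebotarev's theorem for the residue field of a closed point of $V_{\mathbb Q}$. For (C2), first choose that point by Hilbert irreducibility so that the function remains a nonsquare.

**Proposition 4.3.** *For each $t\in K$ there is a unique $t^*\in L$ such that $t^*(x')=t(x)$ for all prime points $x$ in some dense open subset of $\mathcal C$.*

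*Proof.* Uniqueness follows from (C1). Constants are differences of nonconstant elements, so assume $t$ is nonconstant. We may replace $t$ by $(t-a_0)/M$, with $a_0,M$ as in Lemma 4.1. Then $h(\Psi(n))=O(\log(n+1))$ for $n\ge1$.

Enlarge $S$ so that $t$ is a finite morphism $\mathcal C\to\mathbb P^1_{\mathbb Z[1/S]}$. For $p\notin S$, the reduction of $D_n$ depends only on $n\bmod p$. By Proposition 3.9, so does that of $D_n'$. By Gauss's lemma, so does that of $\Psi(n)$. Lemma 4.2 shows that $\Psi(n)=\rho(n)$ for a morphism $\rho$. Enlarge $S$ again so that $\rho$ extends over $\mathbb Z[1/S]$.

Let $\Gamma\subset\mathbb A^1\times\mathcal C'$ be the closed set of pairs $(a,y)$ for which $\sum y_iX_i$ divides the form $\rho(a)$. Let $x$ be a prime point of characteristic $p$, and let $n\ge1$. Then $(n\bmod p,\,x')\in\Gamma$ exactly when $x'$ lies in the reduction of $D_n'$. By Proposition 3.9, this happens exactly when $t(x)=n\bmod p$.

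So for prime points $x$ outside the poles of $t$, the fibre $\Gamma_{x'}$ has exactly one $\mathbb F_p$-point, namely $t(x)$.

By density of the prime points, the generic fibre of $\Gamma$ is not all of $\mathbb A^1_L$. It is therefore the zero set of a monic separable polynomial $G\in L[T]$. Over a dense open subset of $\mathcal C'$, the polynomial $G$ defines $\Gamma$ and has invertible discriminant. By (C1), some prime fibre there has $\deg G$ rational points. Hence $\deg G=1$, and $G=T-t^*$ gives the required element. ∎

By uniqueness, $\sigma(t)=t^*$ is additive and multiplicative, and $\sigma(1)=1$. So $\sigma$ is a field embedding $K\to L$.

Let $g$ represent $\alpha f$. By Proposition 3.9(4), $g/\sigma(f)$ has a square value at every prime point of a dense open set. By (C2), it is a square. Thus $\sigma$ induces $\alpha$, and **Theorem A holds in transcendence degree one**.

## 5. Higher transcendence degree

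Suppose $K$ and $L$ have transcendence degree $m+1\ge2$. We assemble the isomorphisms of residual curves in an ultraproduct. The use of Hilbert irreducibility in this form goes back to Gilmore and Robinson [GR].

### Step 1. Residual curves

Write $L=\mathbb Q(u,s)(\theta)$, where $u=(u_1,\dots,u_m)$ and $s$ form a transcendence basis, and $\theta$ has monic minimal polynomial $G\in\mathbb Q[u,s][\Theta]$. Choose an ultrafilter on $\mathbb Q^m$ containing all Hilbert subsets and all complements of hypersurfaces. In this section, "almost all" refers to this ultrafilter.

For almost all $a$, the ring $L_a=\mathbb Q(s)[\Theta]/(G(a,s,\Theta))$ is a field. The lexicographic valuation of $\mathbb Q(s)(u)$ defined by the $u_i-a_i$ then extends to an Abhyankar valuation $w_a$ of $L$ with residue field $L_a$.

Let $v_a$ be the corresponding valuation of $K$. By Theorem 2.1 and the case of curves, the residual Witt equivalence is induced by an isomorphism $\sigma_a:Kv_a\to L_a$.

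### Step 2. The ultraproduct

Let $\mathbb Q^*$ and $\mathbb Q(s)^*$ be the ultrapowers of $\mathbb Q$ and $\mathbb Q(s)$, and let $L^*$ be the ultraproduct of the $L_a$. Each nonzero element of $L$ is a $w_a$-unit for almost all $a$. Reduction therefore embeds $L$ in $L^*$, sending $\mathbb Q(u)$ into $\mathbb Q^*$. Put $M=\mathbb Q^*(s,\theta)$, so that
$$L\subset M\subset L^*=\mathbb Q(s)^*(\theta).$$

We claim that both extensions are regular. An irreducible polynomial of degree at least two over $\mathbb Q(u)$ has no rational root after almost every specialization. So $\mathbb Q(u)$ is algebraically closed in $\mathbb Q^*$.

Next, $\mathbb Q^*(s)$ consists of the elements of $\mathbb Q(s)^*$ represented by rational functions of bounded degree. By Gauss's lemma, a root in $\mathbb Q(s)$ of a nonzero polynomial over $\mathbb Q[s]$ has degree at most the largest degree of a coefficient. So $\mathbb Q^*(s)$ is algebraically closed in $\mathbb Q(s)^*$.

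Both steps of $\mathbb Q(u,s)\subset\mathbb Q^*(s)\subset\mathbb Q(s)^*$ are therefore regular. Adjoining $\theta$ proves the claim. It also shows that $M$ is the constant extension to $\mathbb Q^*$ of the one-variable function field $L/\mathbb Q(u)$.

### Step 3. An embedding of $K$ in $L^*$

Let $\mathcal O$ be the valuation ring of those $f\in K$ with $v_a(f)\ge0$ for almost all $a$. The maps $\sigma_a$ define a homomorphism $\sigma:\mathcal O\to L^*$ whose kernel is the maximal ideal. For $f\in\mathcal O^\times$,
$$\sigma(f)\equiv\alpha f\quad\text{modulo squares of }L^*.\tag{3}$$

Suppose $f\ne0$ lies in the kernel. Then $f$ is transcendental, since the $v_a$ have residue characteristic zero. By (3), $\alpha(1+cf)$ is a square in $L^*$ for every $c\in\mathbb Q$. By Step 2, it is a square in $L$. So $1+cf$ is a square in $K$.

This is impossible: as in Lemma 2.2, $1+cf$ has a simple zero for all but finitely many $c$. Hence $\mathcal O=K$, and $\sigma$ embeds $K$ in $L^*$.

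### Step 4. The image lies in $L$

Let $K_0$ be the subfield of those $t\in K$ for which $\sigma(t)$ is algebraic over $\mathbb Q^*$. We first check that $K_0\ne K$. Choose $g\in L$ with a simple zero on the curve $L/\mathbb Q(u)$. It still has a simple zero on $M/\mathbb Q^*$, so it is not a constant times a square in $M$. By (3) and Step 2, no representative of $\alpha^{-1}g$ lies in $K_0$.

The complement of a proper subfield generates the field. So it suffices to prove $\sigma(t)\in L$ for $t\notin K_0$.

Write $\tau=\sigma(t)=(\tau_a)$. The constant fields of the $L_a$ have bounded degree over $\mathbb Q$, so $\tau_a$ is nonconstant for almost all $a$. For $c\in\mathbb Q$, let $g_c\in L$ represent $\alpha(t-c)$. By (3), $(\tau-c)/g_c$ is a square in $L^*$.

We bound the degree $\delta_a$ of $\tau_a$ by a Riemann–Hurwitz argument; compare [BT, OA]. There is a constant $B$ bounding both the genus of $L_a$ and the number of geometric zeros and poles of the reductions of $g_1,\dots,g_5$. For almost all $a$ and $c=1,\dots,5$, at most $B$ points in the fibre $\tau_a=c$ have odd multiplicity. That fibre thus has at most $B+\delta_a/2$ points. Riemann–Hurwitz gives
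$$5(\delta_a/2-B)\le2\delta_a+2B-2.$$

So $\delta_a$ is bounded. Consequently $s$ and $\tau_a$ satisfy a nonzero polynomial relation over $\mathbb Q$ of bounded degree, and $\tau$ is algebraic over $\mathbb Q^*(s)$. By Step 2,
$$\tau\in M,\qquad(\tau-c)/g_c\in M^{\times2}\quad\text{for all }c\in\mathbb Q.$$

Now form $M_2=\operatorname{Frac}(M\otimes_LM)$. This is a one-variable function field over $\operatorname{Frac}(\mathbb Q^*\otimes_{\mathbb Q(u)}\mathbb Q^*)$, in which $\tau\otimes1$ is nonconstant. For every $c$, both $\tau\otimes1-c$ and $1\otimes\tau-c$ have the square class of $g_c$. Lemma 2.2 gives $\tau\otimes1=1\otimes\tau$, so $\tau\in L$.

Thus $\sigma(K)\subseteq L$. By (3) and Step 2, $\sigma$ induces $\alpha$. This completes the proof of Theorem A. ∎

## 6. Consequences

**Proof of Corollary B.** Condition 1 implies the others. Condition 2 implies condition 1 by Harrison's criterion and Theorem A.

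The quaternion algebra $(a,b)$ splits if and only if $\{a,b\}=0$ in $K_2^M/2$. It also splits if and only if the pair of Kummer characters $(\chi_a,\chi_b)$ lifts to the group of upper unitriangular $3\times3$ matrices over $\mathbb F_2$. That group is dihedral of order 8, so this condition can be read in $\mathcal G_K$. Hence conditions 3 and 4 each give an isomorphism $\alpha:\operatorname{Sq}K\to\operatorname{Sq}L$ preserving the splitting of quaternion algebras in both directions.

Since $\langle a,b\rangle$ represents $c$ exactly when $(ac,bc)$ splits, it remains to check that $\alpha(-1)=-1$. Put $c=-\alpha^{-1}(-1)$. The algebras $(a,-a)$ split in both fields, so $(a,c)$ splits for every $a\in K^\times$.

Suppose $c$ is a nonsquare. By Hilbert irreducibility, it has a nonsquare value at a closed point of a smooth $\mathbb Q$-variety with function field $K$. Let $a$ be a regular parameter at that point. Then $(a,c)$ has nontrivial residue along $a=0$, a contradiction. So $\alpha$ is a Witt equivalence, and Theorem A applies. ∎

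**Proof of Corollary C.** Let $\Phi$ be the given isomorphism. It matches finite subextensions $K_1\subset\Omega$ with finite subextensions $L_1\subset\Omega'$, and induces isomorphisms $\mathcal G_{K_1}\to\mathcal G_{L_1}$. By the preceding proof, the resulting map on square classes comes from a unique field isomorphism $\sigma_{K_1}:K_1\to L_1$.

The maps on square classes commute with inclusions of fields and with the Galois actions. By Lemma 2.2, so do the $\sigma_{K_1}$. Their union induces $\Phi$. Any field isomorphism inducing $\Phi$ gives the same maps on square classes, which proves uniqueness. ∎

### The questions of Gładki and Marshall

The three questions at the end of [GM1] have the following answers.

1. *Is pure transcendence necessary in [GM1, Theorem 8.6]?* No. Every Witt equivalence between function fields in $n\ge1$ variables over number fields comes from a field isomorphism. That isomorphism identifies the constant fields.

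2. *Does $K(x)\sim L(x)$ imply $K\sim L$?* No. By [BCSS], there is a stably rational, nonrational function field $K_0$ over $\mathbb Q$. Let $j\ge1$ be minimal such that $K_0(x_1,\dots,x_j)$ is rational. Put $K=K_0(x_1,\dots,x_{j-1})$, and let $L$ be the rational function field over $\mathbb Q$ of the same transcendence degree. Then $K(x)\cong L(x)$, but $K\not\sim L$ by Theorem A.

3. *For fixed $n\ge1$ and $m\ge2$, are there infinitely many Witt inequivalent fields $k(x_1,\dots,x_n)$ with $[k:\mathbb Q]=m$?* Yes. Two such fields are Witt equivalent only if their constant fields are isomorphic.

Likewise, Theorem A and Witt's theorem on conics show that the function fields of two conics over a number field $k$ are Witt equivalent exactly when their quaternion algebras are conjugate under $\operatorname{Aut}(k)$. So there are infinitely many classes over every $k$. Together with answer 1, this settles Questions 1–3 of [GM2] affirmatively.
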